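\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\title{All geodesic junctions in Liouville quantum gravity are switches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A point of a metric space is a switch if the geodesics passing through it locally form a Y, and use only two of the three ways of crossing this Y. We prove that in $\gamma$-Liouville quantum gravity, for every $\gamma\in(0,2)$, geodesics meet and part only at switches, except at their endpoints. Thus there is no hub, no crossing at a single point, and every geodesic tree is binary. For any number of points, we then find exactly the null sets of the law of the network of geodesics joining them, edge lengths included. These do not depend on $\gamma$, so the finite-dimensional marginals of all these metrics are mutually absolutely continuous.
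\end{abstract}

\section{Introduction}

Liouville quantum gravity (LQG) is a one-parameter family of random geometries. To a whole-plane Gaussian free field $h$ and a parameter $\gamma\in(0,2)$, it associates a random length metric $D_h$ on $\C$ \cite{DDDF,GMuniq}. For $\gamma=\sqrt{8/3}$, this is locally the metric of the Brownian sphere \cite{MS,GMuniq}, which can be studied with labelled trees. No such description is known for the other values. The subject of this paper is the way in which the geodesics of $D_h$ meet each other.

A geodesic \textbf{passes through} $x$ if $x$ is one of its points other than its endpoints. Two such geodesics have the same \textbf{germ} at $x$ if their images agree near $x$. We call $x$:
\begin{itemize}
\item a \textbf{junction} if the geodesics passing through $x$ have at least two different germs;
\item a \textbf{switch} if they have exactly two germs, which coincide on one side of $x$ and are disjoint on the other.
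\end{itemize}
Junctions exist, because geodesics with a common target merge \cite{GMconf}. Our first result says that they are all of the simplest kind.

\begin{theorem}\label{main}
Let $\gamma\in(0,2)$. Almost surely, every junction of $D_h$ is a switch.
\end{theorem}

This holds for all geodesics simultaneously, and rules out three configurations. There is no \emph{hub}, that is, no point with three disjoint arms any two of which form a geodesic. Two geodesics never \emph{cross}, or touch, at an isolated point interior to both. And there is no \emph{trident}, where three geodesics merge at once, so that the tree of geodesics towards any point is binary away from its root.

Our second result shows that this is the only constraint, apart from the linear inequalities which hold in any metric space. Fix $k\geq2$. A \textbf{pattern} consists of distinct points $a_1,\dots,a_k$ of the plane and simple arcs $P_{ij}$ from $a_i$ to $a_j$, $i<j$, whose union is a finite graph. Patterns are considered up to orientation-preserving homeomorphisms of the plane. A pattern $\Pi$ is \textbf{admissible} if every $a_i$ has degree one and every junction of the family $(P_{ij})$ is a switch. Its vertices are then the $a_i$ and the switches, and we write $E(\Pi)$ for its set of edges. Let $C(\Pi)\subset(0,\infty)^{E(\Pi)}$ be the set of edge lengths for which each $P_{ij}$ is the unique shortest path from $a_i$ to $a_j$ in the graph. This is an open polyhedral cone, possibly empty.

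To speak of lengths we must fix the additive constant of $h$. We take its average on the unit circle to be a standard Gaussian variable, independent of $h$ modulo constants.

\begin{theorem}\label{law}
Let $\gamma\in(0,2)$ and let $a_1,\dots,a_k\in\C$ be distinct. The joint law of the pattern formed by the $D_h$-geodesics between these points and of its edge lengths has the same null sets as
\[\sum_{\Pi\text{ admissible}}\delta_\Pi\otimes\mathrm{Leb}|_{C(\Pi)}.\]
\end{theorem}

The distances between the $a_i$ are sums of edge lengths, which gives the following consequence.

\begin{corollary}
For fixed $k$, the laws of the matrix $(D_h(a_i,a_j))_{i,j\leq k}$ obtained for different values of $\gamma$ and different positions of the points are mutually absolutely continuous.
\end{corollary}

For $k\geq4$, these laws have no density. For instance, with positive probability the four geodesics from $\{a_1,a_2\}$ to $\{a_3,a_4\}$ run through a common edge in the same direction, which forces a linear relation between their lengths.

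Let us describe earlier work. Hubs were introduced by Blanc, Curien and Kahn \cite{BCK}, who found them in the Poisson road metric. Mourichoux \cite{Mou} proved that the Brownian sphere has none, using the Brownian snake, and recorded the question of crossings at a single point. Geodesic stars and the networks between two points were studied in \cite{MQ,LG} for the Brownian sphere, and in \cite{Gw,BK,BGH} for LQG. These works are largely about what happens at the endpoints of geodesics, on which Theorem \ref{main} says nothing. In the directed landscape, the networks between two points were classified by Dauvergne \cite{Dau}. For three points in the Brownian sphere, the law of the six edge lengths was computed by Bouttier and Guitter \cite{BG}. We know of no such formula for more points or other values of $\gamma$, and Theorem \ref{law} does not provide the densities.

Our main input is the strong confluence of geodesics, proved by Miller and Qian \cite{MQ} for the Brownian sphere and by Bhatia and Kavvadias \cite{BK} for LQG. The idea of adding bump functions in good annuli and counting the resulting configurations comes from the proofs of uniqueness of the metric \cite{GMuniq,DG}. Bump functions were used in \cite{CG} to approximate a prescribed metric.

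The proof of Theorem \ref{main} has three steps.
\begin{itemize}
\item We reduce to a hub, a crossing or a trident formed by geodesics with fixed endpoints.
\item We show that such a junction can be split into several by modifying the field in a surrounding annulus. The modification is taken from a finite list which depends only on the field in the annulus. The delicate case is when two of the endpoints are almost indistinguishable from the annulus.
\item The modification has a bounded cost, and its location can be recovered from its outcome. Hence the probability of having two distinct junctions at distance less than $\eps$ does not tend to $0$ with $\eps$, which is absurd.
\end{itemize}

Section 2 collects the tools. Theorem \ref{main} is proved in Section 3, and Theorem \ref{law} in Section 4.

\section{Preliminaries}

We fix $\gamma\in(0,2)$ and set $\xi=\gamma/d_\gamma>0$, where $d_\gamma$ is the dimension of $D_h$. The notation $B(w,r)$ refers to open Euclidean disks, and $B_r=B(0,r)$.

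\subsection{Tame metrics}

By a \emph{metric} we always mean a length metric on $\C$ which induces the Euclidean topology and has compact closed balls. Geodesics have unit speed, and we extend them by constants when speaking of uniform convergence. A geodesic is \emph{unique} if it is the only one between its endpoints. Its subpaths are then unique too. In particular, the intersection of two unique geodesics is empty, a point, or a common subpath.

For a metric $D$ and a bounded continuous function $f$, we let $D^f$ be the metric obtained by multiplying the length element of $D$ by $e^{\xi f}$.

\begin{definition}
A metric is \emph{tame} if:
\begin{itemize}
\item[(T1)] geodesics between points with rational coordinates are unique;
\item[(T2)] whenever geodesics $\eta_n$ converge uniformly to a geodesic $\eta:[0,T]\to\C$, and $0<s<t<T$, we have $\eta([s,t])\subset\eta_n$ for all large $n$.
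\end{itemize}
\end{definition}

Statements like the next one appear in \cite{MQ,BK}. We include the short proof.

\begin{lemma}\label{inner}
For a tame metric, if $\eta:[0,T]\to\C$ is a geodesic and $0<s<t<T$, then $\eta|_{[s,t]}$ is a subpath of a geodesic with rational endpoints, and is therefore unique. Moreover, there are at most countably many junctions.
\end{lemma}

\begin{proof}
Take $0<\eps<\min(s,T-t)$. The geodesics $\zeta$ from $\eta(0)$ to $\eta(T)$ form a compact set, on which the restriction to $[\eps,T-\eps]$ is locally constant by (T2). Hence there are finitely many restrictions. We can therefore choose $s'\in(\eps,s)$ and $t'\in(t,T-\eps)$ which are not endpoints of a component of $\{u:\zeta(u)\neq\eta(u)\}$ for any $\zeta$. Then every geodesic from $\eta(s')$ to $\eta(t')$ passes through $\eta(s'')$ and $\eta(t'')$ for some $s''\in(s',s)$ and $t''\in(t,t')$.

Let rational points tend to $\eta(s')$ and $\eta(t')$. Along a subsequence, the geodesics between them converge to a geodesic from $\eta(s')$ to $\eta(t')$. By (T2), one of them contains such points $\eta(s'')$ and $\eta(t'')$, and by (T1) it contains $\eta([s'',t''])$.

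It follows that each junction is an endpoint of the intersection of two geodesics with rational endpoints.
\end{proof}

Let $A\subset\C$ be open. A metric $D$ is a \emph{completion} of a metric $\Delta$ on $A$ if all paths in $A$ have the same length for $D$ and for $\Delta$. In this case, if $x\in A$ and either $D(x,y)$ or $\Delta(x,y)$ is less than $\Delta(x,\partial A)$, then the two distances are equal and are realized by the same geodesics.

\begin{lemma}\label{local}
Let $\Delta$ be tame.
\begin{enumerate}
\item[(i)] Let $D_n$ be completions of $\Delta$ on $A$, and let $\eta_n$ be $D_n$-geodesics with bounded lengths, contained in a compact subset of $A$. Along a subsequence, $\eta_n$ converges uniformly to a path which is locally a $\Delta$-geodesic, and the conclusion of (T2) holds.
\item[(ii)] Let $g_n$ be uniformly bounded continuous functions which tend to $0$ uniformly, or whose supports shrink to a point. Let $P$ be a unique $\Delta$-geodesic, and let $P_n$ be $\Delta^{g_n}$-geodesics with the same endpoints. Then $P_n\to P$ uniformly. If $P$ passes through $y$, and $g_n$ vanishes on a fixed neighborhood of $y$ for large $n$, then $y\in P_n$ for large $n$.
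\end{enumerate}
\end{lemma}

\begin{proof}
For (i), there is $\tau>0$ such that all subpaths of $\eta_n$ of length $\tau$ are $\Delta$-geodesics. Apply the Arzel\`a--Ascoli theorem, and then (T2) on overlapping time intervals.

For (ii), we have $\Delta^{g_n}\to\Delta$ locally uniformly. For shrinking supports, this is seen by replacing the part of a path between its first and last visits to the support by a $\Delta$-geodesic. So every subsequential limit of $P_n$ is a $\Delta$-geodesic, and equals $P$. The last claim follows from (i).
\end{proof}

\subsection{The LQG metric}

We use the following known facts. Almost surely, $D_h$ is a metric in the above sense \cite{GMuniq,DFGPS}, and it satisfies the axioms of \cite{GMuniq}:
\begin{itemize}
\item the lengths of paths in an open set $A$ are determined by $h|_A$;
\item almost surely, $D_{h+f}=D_h^f$ for all bounded continuous $f$;
\item for fixed $w\in\C$ and $r>0$, $D_{h(w+r\cdot)}$ is a constant multiple of $D_h(w+r\cdot,w+r\cdot)$.
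\end{itemize}
The geodesic between two fixed points is almost surely unique \cite{MQsle}. Almost surely, any two geodesics starting from a fixed point coincide for a positive time \cite{GMconf}. The strong confluence theorem of \cite{BK} states that almost surely, whenever geodesics converge in the Hausdorff sense to a geodesic, they eventually coincide with it outside any given neighborhood of its endpoints. Hence $D_h$ is almost surely tame.

Modulo constants, $h(w+r\cdot)$ has the law of $h$. For $f\in C_c^\infty(\C)$ and $c\in\R$, the laws of $h+f+c$ and $h$ are equivalent. For an event $F$ which depends only on the field modulo constants, the Cameron--Martin formula gives
\begin{equation}\label{CM}
\P\big(h+f\in F,\ |(h,f)_\nabla|\leq M\big)\leq e^{M+(f,f)_\nabla/2}\,\P(h\in F),
\end{equation}
where the Dirichlet product $(\cdot,\cdot)_\nabla$ is invariant under translation and scaling.

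For $z\in\C$, let $w_n(z)$ be the lower left corner of the half-open dyadic square of side $2^{-n-3}$ containing $z$. Note that $|z-w_n(z)|<2^{-n}/4$.

\begin{lemma}\label{scales}
Let $L>1$ and $\theta>0$. There is $p<1$ with the following property. Let $E$ be an event of probability at least $p$, determined by the restriction of $h$ to $\{1/2<|x|<L\}$ modulo constants. Then almost surely, for every $z\in\C$, the set of $n$ such that $h(w_n(z)+2^{-n}\cdot)\in E$ has lower density at least $1-\theta$.
\end{lemma}

\begin{proof}
We recall \cite[Lemma 3.1]{GMlocal}. Given $0<s_1<s_2<1$, $a>0$ and $b<1$, there are $p<1$ and $c>0$ as follows. Suppose that $r_{j+1}\leq s_1r_j$, and that $E_j$ is an event of probability at least $p$ determined by $h$ on $\{s_1r_j<|x|<s_2r_j\}$ modulo constants. Then the probability that fewer than $bJ$ of $E_1,\dots,E_J$ occur is at most $ce^{-aJ}$.

The point $w_N(z)$ determines $w_n(z)$ for $n\leq N$, and the $n$-th event depends only on the field in $\{2^{-n}/4<|x-w_N(z)|<2L2^{-n}\}$. Take $s_1=1/(16L)$, $s_2=1/2$, and $q$ with $2^{-q}\leq s_1$. Apply the result in each residue class of $n$ modulo $q$, with $a=3q$ and $b=1-\theta$. The failure probability is $O(e^{-3N})$, while $w_N(z)$ takes $O(4^N)$ values for $z$ in a bounded set. We conclude with the Borel--Cantelli lemma.
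\end{proof}

\subsection{Wiring a graph into a metric}

Fix a countable family $\cX$ of smooth compactly supported functions with values in $[0,1]$ such that, for every compact set $K$ and open set $U\supset K$, some $\chi\in\cX$ equals $1$ on $K$ and is supported in $U$. For $A$ open, let $\cF(A)$ be the countable set of integer multiples of the elements of $\cX$ supported in $A$.

Write $N_n(K)$ for the closed Euclidean $1/n$-neighborhood of $K$. Let $K\subset A$ be a finite union of disjoint compact connected sets $K_v$, and let $\Delta$ be a metric. A sequence $f_n\in\cF(A)$ \emph{contracts} $K$ if $f_n\leq0$, $f_n$ is supported in $N_n(K)$, and any two points of the same $N_n(K_v)$ are joined by a path in $A$ whose $\Delta^{f_n}$-length is $o(1)$, uniformly. Such sequences exist. Indeed, $K_v$ has finite diameter for the internal metric of the interior of $N_{2n}(K_v)$, so it suffices to make $f_n$ negative enough on $N_{2n}(K)$.

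\begin{lemma}\label{wiring}
Let $\Delta$ be tame, and let $H$ be a finite simple graph embedded in an open set $A$, with edge lengths $\ell_e>0$. Cut each edge at an interior point, which divides $H$ into closed stars $S_v$, and let $U_v\subset A$ be an open neighborhood of $S_v$. For every small enough $\eps>0$, there exist:
\begin{itemize}
\item disjoint compact connected sets $K_v$ with $v\in K_v\subset U_v$, whose union we call $K$;
\item for the edges $e=vv'$, disjoint $\Delta$-geodesics $\beta_e\subset U_v\cap U_{v'}$ from $K_v$ to $K_{v'}$, called \emph{bridges}, of length $\eps\ell_e$ and meeting $K$ only at their endpoints;
\end{itemize}
with the following property. Let $(f_n)$ contract $K$, let $g_n$ be continuous functions tending uniformly to $0$, and let $D_n$ be completions of $\Delta$ on $A$. Suppose that $\pi$ is the unique shortest path of $H$ from $v$ to $v'$, and let $Q_n$ be a $D_n^{f_n+g_n}$-geodesic between a point of $N_n(K_v)$ and a point of $N_n(K_{v'})$. Then, for large $n$, $Q_n$ is the concatenation, in the order given by $\pi$, of:
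\begin{enumerate}
\item[(a)] a piece for each vertex $u$ of $\pi$, whose length tends to $0$ and which eventually lies in any given neighborhood of $K_u$;
\item[(b)] a piece for each edge $e$ of $\pi$, which converges uniformly to $\beta_e$.
\end{enumerate}
Moreover, $Q_n$ eventually contains any given compact part of the interior of these bridges near which the $g_n$ vanish.
\end{lemma}

\begin{proof}
Remove a small open arc around each cut point, leaving disjoint connected sets $S'_v\subset S_v$. For $e=vv'$, let $\eta_e$ be a shortest $\Delta$-geodesic from $S'_v$ to $S'_{v'}$. If the removed arcs are small, $\eta_e$ is close to the cut point of $e$. We may thus assume that the $\eta_e$ are disjoint, that $\eta_e\subset U_v\cap U_{v'}$, and that $\eta_e$ avoids the other stars. Let $\beta_e$ be the central part of $\eta_e$ of length $\eps\ell_e$, and form the sets $K_v$ by adding the two remaining parts of $\eta_e$ to $S'_v$ and $S'_{v'}$.

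The sets obtained for $\eps=0$ meet only at the midpoints of the $\eta_e$, near which they consist of the two halves of $\eta_e$. So for small $\eps$, we have $\Delta(K_v,K_{v'})=\eps\ell_e$ when $e=vv'$, and by Lemma \ref{inner} this distance is realized only by $\beta_e$. For small $\eps$, the distances between non-adjacent sets, and from $K$ to $\partial A$, also exceed $\eps\sum_e\ell_e$.

The length of $Q_n$ is at most $\eps\ell(\pi)+o(1)$, as we see by following the bridges of $\pi$. Set $v_0=v$. If $v_p\neq v'$, consider the piece of $Q_n$ from its last visit to $N_n(K_{v_p})$ to its next visit to $N_n(K)$, which takes place in $N_n(K_{v_{p+1}})$ for a new vertex $v_{p+1}$. This piece stays in $A$, and its length is at least $\Delta(K_{v_p},K_{v_{p+1}})-o(1)$. Comparing with the upper bound, we find that $(v_p)=\pi$ for large $n$, that these pieces converge to the bridges, and that the other pieces have length $o(1)$. The latter cannot leave a given neighborhood of $K_u$, since they would have to cross a region of fixed positive width where $f_n=0$. The last claim follows from Lemma \ref{local}(i).
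\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Three degenerate configurations}

Let $\cG$ be one of the following graphs, given by their edges:
\[\{12,13,23\}\ \text{(hub)},\qquad\{12,34\}\ \text{(crossing)},\qquad\{14,24,34\}\ \text{(trident)}.\]
Consider a metric $D$ and distinct points $a_i$ indexed by the vertices of $\cG$, such that the geodesic $P_{ij}$ from $a_i$ to $a_j$ is unique for each $ij\in\cG$. We say that this configuration is \emph{degenerate at $z$} if there are nontrivial geodesics $\alpha_i$ from $z$ to $a_i$, called the \emph{arms}, which meet only at $z$ and satisfy $P_{ij}=\alpha_i\cup\alpha_j$ for all $ij\in\cG$. The arms are then unique geodesics.

\begin{lemma}\label{reduction}
If a tame metric has a junction $z$ which is not a switch, then for one of the three graphs $\cG$, some configuration of rational points is degenerate at $z$.
\end{lemma}

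\begin{proof}
By Lemma \ref{inner}, two halves of geodesics passing through $z$ either coincide near $z$, or meet only at $z$ in some neighborhood of it. So the germs at $z$ are the edges of a simple graph, whose vertices are the germs of these halves. This graph has at least two edges and is not a path with two edges. It therefore contains a triangle, two disjoint edges, or three edges with a common vertex.

We get geodesics $\eta_i:[0,2t]\to\C$ from $z$, otherwise disjoint, such that $\eta_i\cup\eta_j$ is a geodesic for $ij\in\cG$. Let rational points $a_i$ tend to $\eta_i(t)$. By Lemma \ref{inner}, $P_{ij}$ converges to $\eta_i([0,t])\cup\eta_j([0,t])$, and by (T2) it eventually contains $\eta_i([0,t/2])\cup\eta_j([0,t/2])$. By uniqueness, its part between $z$ and $a_i$ does not depend on $j$, and two such parts meet only at $z$.
\end{proof}

To any configuration, degenerate or not, we attach a set $V(D)$ of at most three points. For the crossing, it consists of the endpoints of $P_{12}\cap P_{34}$. For the two other graphs, it consists of the last common point of $P_{ij}$ and $P_{il}$, starting from $a_i$, for each pair of edges $ij,il\in\cG$. If the configuration is degenerate at $z$, then $V(D)=\{z\}$.

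\subsection{Splitting a junction from a surrounding annulus}

This subsection is deterministic. Fix $\cG$ and $R\geq2$, and set $A=\{1/2<|x|<2R\}$.

\begin{definition}
A \emph{scenario} over a metric $\Delta$ is a completion $D$ of $\Delta$ on $A$, together with points $a_i\notin\overline{B_{2R}}$, such that:
\begin{itemize}
\item the geodesics $P_{ij}$, $ij\in\cG$, are unique for each metric $D^f$ with $f\in\cF(A)$;
\item for $D$, the configuration is degenerate at a point $z$ with $|z|<1/4$;
\item this point satisfies
\begin{equation}\label{confine}
\max_{|x|=1}D(z,x)\leq\tfrac15D(z,\partial B_R).
\end{equation}
\end{itemize}
A function $f\in\cF(A)$ \emph{splits} the scenario if $V(D^f)$ has at least two points and meets $B_{2R}$.
\end{definition}

\begin{proposition}\label{split}
If $\Delta$ is tame, there is a finite subset of $\cF(A)$ such that every scenario over $\Delta$ is split by one of its elements.
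\end{proposition}

\begin{proof}
Enumerate $\cF(A)$, and suppose that for each $n$ there is a scenario which none of the first $n$ functions splits. We denote its metric, endpoints, junction and arms by $D_n$, $a_{i,n}$, $z_n$ and $\alpha_{i,n}$. We pass to subsequences freely. Given any sequence $(f_n)$ in $\cF(A)$, we can extract a subsequence of the scenarios so that $f_n$ does not split the $n$-th one. We will choose $(f_n)$ so as to contradict this. Primes refer to the metric $D_n'=D_n^{f_n}$.

\medskip\noindent\emph{Step 1: passing to the limit.}
Let $s_n=D_n(z_n,\partial B_R)/5$. By \eqref{confine},
\[4s_n\leq\Delta(\partial B_1,\partial B_R)\leq5s_n,\]
so we may assume that $s_n\to s\in(0,\infty)$. The functions
\[\rho_n=D_n(z_n,\cdot),\qquad\varphi_{i,n}=D_n(a_{i,n},\cdot)-D_n(a_{i,n},z_n)\]
are $1$-Lipschitz for the internal metric of $\Delta$ on $A$, and uniformly bounded on the unit circle. We may assume that they converge locally uniformly on $A$, to $\rho$ and $\varphi_i$.

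After time $s_n$, an arm cannot visit the unit circle, so it stays outside the unit disk. Hence the part of $\alpha_{i,n}$ between its last visit to $\partial B_{3/4}$ and time $4s$ lies in $A_0=\{3/4\leq|x|\leq R\}$. By Lemma \ref{local}(i), we may assume that it converges to a path $\alpha_i:[t_i,4s]\to A_0$, with $t_i<s$, and that each compact part of $\alpha_i((t_i,4s))$ is eventually contained in $\alpha_{i,n}$. In particular, the sets $\alpha_i((t_i,4s))$ are disjoint. We have $\rho\leq s$ on the unit circle, and
\begin{equation}\label{data}
|\varphi_i|\leq\rho,\qquad\rho(\alpha_i(t))=t=-\varphi_i(\alpha_i(t)),\qquad\varphi_i+\varphi_j\geq0\quad\text{for }ij\in\cG.
\end{equation}

For $i\neq j$, we call $(i,j)$ a \emph{tie} if $\varphi_i(\alpha_j(3s))=-3s$. This means that, in the limit, going from $a_i$ to the junction along the $j$-th arm costs nothing extra. In that case $\varphi_i(\alpha_j(t))=-t$ for all $t\in[s,3s]$, and $ij\notin\cG$ by \eqref{data}. In particular, a hub has no tie.

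Finally, suppose that $(f_n)$ contracts a set $K\subset A$, and let $ij\in\cG$. For all $u,v\in A$,
\begin{equation}\label{excess}
D'_n(a_{i,n},a_{j,n})-D_n(a_{i,n},a_{j,n})\leq\varphi_{i,n}(u)+D'_n(u,v)+\varphi_{j,n}(v).
\end{equation}
If the left-hand side is negative, then $P'_{ij}$ meets $N_n(K)$. Let $u_n$ and $v_n$ be its first and last points in this set. Since $D'_n\leq D_n$, its parts before $u_n$ and after $v_n$ are $D_n$-geodesics, and \eqref{excess} is an equality for $(u,v)=(u_n,v_n)$.

\medskip\noindent\emph{Step 2: there is no tie.}
Let $c_i$ be the last point of $\alpha_i$ on the unit circle, and let $x_i=\alpha_i(3s)$. We build a graph $H$ from the parts of the $\alpha_i$ between $c_i$ and $x_i$, and from arcs of the unit circle. Its leaves are the $x_i$, and all its edges get length $1$.

For the hub, we use the whole circle, so that $H$ is a triangle with three pendant edges. In the other cases, we use three of the four arcs between the $c_i$. Then $H$ is a tree with two inner vertices, each adjacent to two leaves. For the crossing, we choose the omitted arc so that $x_1$ and $x_2$ have different neighbors. This is possible because two different pairings of the leaves can be obtained. In all cases, $x_i$ and $x_j$ are joined by a unique shortest path $\pi_{ij}$, with at most three edges.

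By \eqref{data} and the absence of ties, $\varphi_i>-3s$ on $H\setminus\{x_i\}$. So there are $\kappa\in(0,s)$ and neighborhoods $U_v$ of the stars of $H$, relatively compact in $A$, such that for every $i$,
\[\varphi_i\geq-3s-\kappa\ \text{ on }U_{x_i},\qquad\varphi_i\geq-3s+2\kappa\ \text{ on }U_v\text{ for }v\neq x_i.\]
Apply Lemma \ref{wiring} with $3\eps<\kappa$, and let $(f_n)$ contract $K$. For $ij\in\cG$, the choice $(u,v)=(x_i,x_j)$ bounds the left-hand side of \eqref{excess} by $-6s+3\eps+o(1)$. The equality case then forces $u_n\in N_n(K_{x_i})$ and $v_n\in N_n(K_{x_j})$ for large $n$. Thus Lemma \ref{wiring} describes the part of $P'_{ij}$ between $u_n$ and $v_n$: it runs through the bridges of $\pi_{ij}$, and stays away from the midpoints of the other bridges.

Suppose that two of the paths $\pi_e$, $e\in\cG$, visit an inner vertex $u$ and share exactly one edge there. Follow the two geodesics from the middle of the shared bridge towards $K_u$. They must part before the midpoints of their next bridges, which gives a point of $V(D'_n)\cap A$. For each of the three graphs, some path $\pi_e$ visits two inner vertices, and is in this situation with another path at both of them. We get two points of $V(D'_n)\cap A$, on opposite sides of the midpoint of the central bridge of $P'_e$. Hence $f_n$ splits the scenario.

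\medskip\noindent\emph{Step 3: a crossing with a tie.}
By symmetry, assume that $(3,1)$ is a tie. By \eqref{data}, at the point $\alpha_1(t)$ with $t\in[s,3s]$ we have
\[\varphi_1=\varphi_3=-t,\qquad\varphi_2=\varphi_4=t.\]
By Lemma \ref{inner}, there is $t_0\in(s,2s)$ such that $y_0=\alpha_1(t_0)$ is not a junction of $\Delta$. Let $(f_n)$ contract $K=\alpha_1([t_0,2s])$.

Let $(i,j)$ be $(1,2)$ or $(3,4)$. The left-hand side of \eqref{excess} is at most $t_0-2s+o(1)$, and the equality case shows that $v_n\to y_0$. After $v_n$, the function $\varphi_{j,n}$ decreases at unit speed along $P'_{ij}$. Along a subsequence, a short initial portion of this part converges to a path $\zeta$ from $y_0$ along which $\varphi_j$ decreases at unit speed. The function $\varphi_j$ also decreases at unit speed when we run $\alpha_1$ backwards towards $y_0$. So the concatenation of these two paths is, near $y_0$, a $\Delta$-geodesic passing through $y_0$. Since $y_0$ is not a junction, $\zeta$ starts by running backwards along $\alpha_1$.

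By Lemma \ref{local}(i), for large $n$ the geodesics $P'_{12}$ and $P'_{34}$ share a nontrivial segment of $\alpha_{1,n}([0,2s])$, after their last visits to $N_n(K)$. From this segment on, both are $D_n$-geodesics. By uniqueness, $P'_{12}$ follows $\alpha_{1,n}$ to $z_n$, and then $\alpha_{2,n}$. If $P'_{34}$ stays with it until $z_n$, it must continue along $\alpha_{4,n}$. Hence $P'_{12}\cap P'_{34}$ is a nontrivial arc with an endpoint in $\alpha_{1,n}([0,2s])\subset B_R$, and $f_n$ splits the scenario.

\medskip\noindent\emph{Step 4: a trident with a tie.}
Again we may assume that $(3,1)$ is a tie. This time we increase the metric. Fix $0<\tau<s/2$ with $2\tau<\Delta(A_0,\partial A)$. Consider the compact family of $\Delta$-geodesics $\eta:[-\tau,\tau]\to A_0$ such that $\rho(\eta(t))=2s+t$ for all $t$. By (T2), the map $\eta\mapsto\eta(0)$ is locally constant, so its image is finite. Let $Y$ be this image, deprived of the three points $\alpha_l(2s)$, $l\in\{1,2,4\}$.

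Choose a compact neighborhood $U\subset A$ of $Y$ on which $|\rho-2s|<\tau$, and which avoids $\alpha_l([s,3s])$ for $l\in\{1,2,4\}$. For large $n$, it avoids the whole arms $\alpha_{l,n}$ for these $l$. Take $f_n=\chi$, where $\chi\in\cX$ equals $1$ on $Y$ and is supported in $U$. Then $P_{14}$ and $P_{24}$ are still geodesics for $D'_n$, so $z_n\in V(D'_n)$. It remains to see that, for large $n$, $z_n$ is not the first point of $P'_{34}$ on $P_{14}\cup P_{24}$. Suppose the contrary along a subsequence, and let $Q_n$ be the part of $P'_{34}$ from $z_n$ to $a_{3,n}$.

Consider the path which follows a $D_n$-geodesic from $a_{3,n}$ to $\alpha_{1,n}(3s)$, and then $\alpha_{1,n}$ to $z_n$. Because of the tie, its $D_n$-length is $D_n(a_{3,n},z_n)+o(1)$. It avoids $U$, since $\varphi_{3,n}\leq-3s+o(1)$ on its first part, whereas $\varphi_3\geq-2s-\tau$ on $U$. Hence the $D'_n$-length of $Q_n$ is at most $D_n(a_{3,n},z_n)+o(1)$. Parametrizing $Q_n$ by $D_n$-length, we deduce that
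\[\sup_t\big|\rho_n(Q_n(t))-t\big|\to0\qquad\text{and}\qquad\int\big(e^{\xi\chi(Q_n(t))}-1\big)dt\to0.\]
As for the arms, \eqref{confine} shows that $Q_n([2s-\tau,2s+\tau])\subset A_0$. Along a subsequence, this portion converges to an element $\eta$ of the family above, on which $\chi$ vanishes. Thus $\eta(0)=\alpha_l(2s)$ for some $l\in\{1,2,4\}$. Applying Lemma \ref{local}(i) in $A\setminus U$, we find that $Q_n$ passes through $\alpha_l(2s)$ for large $n$. But this point belongs to $\alpha_{l,n}\setminus\{z_n\}$, a contradiction. So $\chi$ splits the scenario.
\end{proof}

\subsection{Counting the modifications}

Fix $\cG$ and distinct rational points $a_i$. Let $\mathcal D$ be the event that this configuration is degenerate for $D_h$, at a point that we call $z$. By Lemma \ref{reduction}, we need to prove that $\P(\mathcal D)=0$.

We first check that \eqref{confine} holds at most scales. Write $w_n=w_n(z)$ and $\Gamma_n=\partial B(w_n,2^{-n})$.

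\begin{lemma}\label{confined}
There is a deterministic $R\geq2$ such that, almost surely on $\mathcal D$, the set of $n$ satisfying
\[\max_{x\in\Gamma_n}D_h(z,x)\leq\tfrac15D_h\big(z,\partial B(w_n,R2^{-n})\big)\]
has lower density at least $5/8$.
\end{lemma}

\begin{proof}
Let $E$ be the event that the diameter of $\partial B_1$, for the internal metric of $\{1/2<|x|<2\}$, is at most $C\,D_h(\partial B_1,\partial B_{3/2})$. Choose $C\geq1$ so large that Lemma \ref{scales} applies with $\theta=1/8$. Call $n$ good if $h(w_n+2^{-n}\cdot)\in E$.

Let $l_n=D_h(z,\Gamma_n)$, and let $\delta_n$ be the $D_h$-diameter of $\Gamma_n$. For large $n$, a geodesic passing through $z$ hits $\Gamma_n$ on both sides of $z$, so that $\delta_n\geq2l_n$. The circle $\Gamma_{n-1}$ surrounds $B(w_n,\frac32\,2^{-n})$. Hence $(l_n)$ is decreasing, and for large good $n$,
\[l_{n-1}\geq l_n+\delta_n/C\geq(1+2/C)\,l_n,\qquad\max_{\Gamma_n}D_h(z,\cdot)\leq l_n+\delta_n\leq C\,l_{n-1}.\]
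Choose $m$ with $(1+2/C)^{m/2}\geq5C$, and set $R=2^{m+2}$. If $n$ is good, and so are at least half of $n-m,\dots,n-1$, then $l_{n-m-1}\geq5C\,l_{n-1}$. This gives the inequality, since $\Gamma_{n-m-1}\subset B(w_n,R2^{-n})$. These two conditions fail on sets of upper density at most $1/8$ and $2/8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $R$ from Lemma \ref{confined}, and let $A=\{1/2<|x|<2R\}$. Let $E_{N,M}$ be the event that every scenario over $D_h$ is split by one of the first $N$ elements of $\cF(A)$, and that $|(h,f)_\nabla|\leq M$ for each of these elements. This event is determined by $h|_A$ modulo constants. It is universally measurable, since the failure of the first condition is the projection of a Borel condition on the scenario. By Proposition \ref{split}, we can fix $N$, and then $M$, so that Lemma \ref{scales} applies to $E_{N,M}$ with $\theta=1/8$. Below, $f$ ranges over these $N$ functions, and $f_{w,n}=f(2^n(\cdot-w))$. Almost surely, the geodesics $P_{ij}$ are unique for all the countably many metrics involved.

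By Lemmas \ref{scales} and \ref{confined}, almost surely on $\mathcal D$, for a set of $n$ of lower density at least $1/2$, the rescaled configuration is a scenario and is split by some $f$. For such $n$ and $f$, the set $V(D_{h+f_{w_n,n}})$ has at least two points and meets $B(w_n,2R2^{-n})$.

Moreover, these sets shrink to $z$ as $n\to\infty$. Indeed, by Lemma \ref{local}(ii), the perturbed geodesics converge to the $P_{ij}$, which is enough for the crossing. In the other cases, fix a small $t>0$. By the same lemma, the perturbed geodesics from $a_i$ eventually pass through $\alpha_i(t)$, so they coincide up to that point. Their last common points can therefore only accumulate on $\alpha_i([0,t])$.

Fix $\eps>0$. For $w\in2^{-n-3}\Z^2$, define
\[F_{w,n}=\big\{0<\diam V(D_h)<\eps,\ \ V(D_h)\cap B(w,2R2^{-n})\neq\varnothing\big\},\]
where the diameter is Euclidean. Let $G_n$ be the event that $h+f_{w,n}\in F_{w,n}$ and $|(h,f_{w,n})_\nabla|\leq M$ for some $w$ and $f$. We have shown that on $\mathcal D$, the events $G_n$ occur with lower density at least $1/2$. By Fatou's lemma,
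\[\limsup_{n\to\infty}\P(G_n)\geq\tfrac12\P(\mathcal D).\]
On the other hand, $V(D_h)$ has at most three points, so for each $n$ at most $3(32R+1)^2$ of the events $F_{w,n}$ occur. By \eqref{CM},
\[\P(G_n)\leq\sum_fe^{M+(f,f)_\nabla/2}\sum_w\P(F_{w,n})\leq C'\,\P\big(0<\diam V(D_h)<\eps\big),\]
where $C'$ depends neither on $n$ nor on $\eps$. Letting $\eps\to0$ gives $\P(\mathcal D)=0$.
\end{proof}

\section{Proof of Theorem \ref{law}}

Fix $a_1,\dots,a_k$, and call a metric \emph{regular} if the geodesics $P_{ij}$ between these points are all unique. Their union is then a finite graph. Throughout this section, $\Delta=D_h$. Almost surely, $\Delta$ is tame and $\Delta^f$ is regular for every $f\in\cF(\C)$.

By confluence at fixed points, each $a_i$ has degree one in the pattern of $\Delta$. By Theorem \ref{main}, this pattern is admissible, and by uniqueness its edge lengths lie in the corresponding cone. It remains to show that, for an admissible pattern $\Pi$ and a Borel set $Z\subset C(\Pi)$, the event
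\[F_Z=\{D_h\text{ is regular, with pattern }\Pi\text{ and edge lengths in }Z\}\]
has probability zero if and only if $Z$ has Lebesgue measure zero.

We use a classical consequence of the Schoenflies theorem. If a finite graph is embedded in the plane, then every embedding which is uniformly close enough to this one has the same cyclic orders and the same nesting of cycles, and so differs from it by an orientation-preserving homeomorphism of the plane.

Write $E=E(\Pi)$ and $t\cdot\chi=\sum_{e\in E}t_e\chi_e$.

\begin{definition}
A \emph{chart} based at $f\in\cF(\C)$ consists of nonzero functions $\chi_e\in\cX$ with disjoint supports, a number $\delta>0$, and bi-Lipschitz functions $L_e:(-\delta,\delta)\to\R$, for $e\in E$, with the following property. Whenever $t\in(-\delta,\delta)^E$ and $\Delta^{f+t\cdot\chi}$ is regular, its pattern is $\Pi$ and its edge lengths are $(L_e(t_e))_{e\in E}$. The \emph{range} of the chart is the open box $\prod_eL_e((-\delta,\delta))$.
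\end{definition}

\begin{lemma}\label{chart0}
If $\Delta$ has pattern $\Pi$, there is a chart based at $0$.
\end{lemma}

\begin{proof}
On each edge $e$, choose three interior points $p_e,m_e,q_e$, in this order. Take $\chi_e\in\cX$ with $\chi_e(m_e)=1$, supported in a small disk which meets the graph only strictly between $p_e$ and $q_e$. Set $\lambda_e(u)=\Delta^{u\chi_e}(p_e,q_e)$.

The function $\lambda_e$ is bi-Lipschitz near $0$. Indeed, let $u<u'$ be close to $0$. We have $\lambda_e(u')\leq e^{\xi(u'-u)}\lambda_e(u)$. Conversely, a geodesic realizing $\lambda_e(u')$ is close to the edge by Lemma \ref{local}(ii), so the length it spends in $\{\chi_e\geq1/2\}$ is bounded below. Measuring it in $\Delta^{u\chi_e}$ gives $\lambda_e(u)\leq\lambda_e(u')-c(u'-u)$ for some $c>0$.

By Lemma \ref{local}(ii) again, the following holds for small $t$.
\begin{itemize}
\item[$(*)$] For each edge $e$ of $P_{ij}$, the perturbed geodesic from $a_i$ to $a_j$ passes through $p_e$ and $q_e$, and stays uniformly close to $P_{ij}$ between them. Outside these portions, it avoids the supports of all the $\chi_e$.
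\end{itemize}
Outside these portions, the old and new geodesics both avoid the perturbation, so they coincide by uniqueness. Between $p_e$ and $q_e$, the new geodesic has length $\lambda_e(t_e)$, and if the new metric is regular this portion does not depend on $ij$. Thus the pattern is unchanged, and the length of $e$ is increased by $\lambda_e(t_e)-\lambda_e(0)$.
\end{proof}

\begin{lemma}\label{chart1}
For every $\ell\in C(\Pi)$, there are a rational number $\eps>0$ and a chart whose range contains $\eps\ell$.
\end{lemma}

\begin{proof}
Draw $\Pi$ with its leaves at $a_1,\dots,a_k$. Subdivide its edges, and share out their lengths $\ell_e$, to get a simple graph $H$ whose stars have neighborhoods $U_v$ of small diameter. Each arc of $\Pi$ is a unique shortest path of $H$. Apply Lemma \ref{wiring} with $A=\C$ and $\eps$ rational, and let $(f_n)$ contract $K$.

We first show that $\Delta^{f_n}$ has pattern $\Pi$ for large $n$, with edge lengths tending to $\eps\ell$. Cut its geodesics $P_{ij}$ at the midpoints of the bridges. Each portion is associated with a vertex $v$ of $H$, lies in $U_v$, and by uniqueness is determined by its endpoints. If $v$ has degree one or two, there is thus a single portion, whose length tends to the total length of the adjacent half-bridges. If $v$ is a switch, there are two portions. They start along a common bridge, end along different bridges and have a connected intersection, so they form a Y. By the last claim of Lemma \ref{wiring}, the lengths of its three branches tend to those of the three half-bridges.

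Portions associated with different vertices are far apart, unless they end at the same midpoint. In that case they leave it in opposite directions, and by uniqueness they do not meet again. Hence the union of the geodesics is an embedding of $H$ which sends each $S_v$ into $U_v$, and the arcs of $\Pi$ to the $P_{ij}$. If the $U_v$ are small enough, its pattern is $\Pi$.

Now, for each $e\in E$, pick one of the bridges along $e$, and choose $p_e,m_e,q_e$ in its interior. Choose $\chi_e$ as in Lemma \ref{chart0}, with a support which also avoids $K$ and the other bridges. By Lemma \ref{wiring}, applied with $g_n=t_n\cdot\chi$ for arbitrary sequences $t_n\to0$, there are $\delta>0$ and $n_0$ such that $(*)$ holds for the perturbation $\Delta^{f_n+t\cdot\chi}$ of $\Delta^{f_n}$, for all $n\geq n_0$ and $t\in(-\delta,\delta)^E$. As in Lemma \ref{chart0}, after reducing $\delta$ we obtain a chart based at $f_n$, with
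\[L_e(u)=\ell_{e,n}+\lambda_e(u)-\lambda_e(0),\]
where $\ell_{e,n}$ is the length of $e$ for $\Delta^{f_n}$. Neither $\lambda_e$ nor $\delta$ depends on $n$, and $\ell_{e,n}\to\eps\ell_e$. So the range contains $\eps\ell$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{law}]
Suppose first that $Z$ has measure zero. For a family $\chi=(\chi_e)$ as in the definition of a chart, let $G_\chi$ be the event that $\{t:h+t\cdot\chi\in F_Z\}$ has measure zero in some neighborhood of $0$. By Lemma \ref{chart0}, up to a null event, $F_Z$ is covered by the countably many events $G_\chi$.

Fix $\chi$, and write $h=h^\perp+X\cdot\chi$, where $X$ is a nondegenerate Gaussian vector of $\R^E$ independent of $h^\perp$. Given $h^\perp$, consider the set of values of $X$ for which $F_Z\cap G_\chi$ holds. It has measure zero in a neighborhood of each of its points, hence has measure zero. Therefore $\P(F_Z\cap G_\chi)=0$, and $\P(F_Z)=0$.

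Conversely, suppose that $\P(F_Z)=0$. By equivalence of laws and Fubini's theorem, almost surely, for all $f\in\cF(\C)$, all families $\chi$ and all rational $\eps>0$, the following holds for almost every $t\in\R^E$: the metric $\eps^{-1}\Delta^{f+t\cdot\chi}$ is regular, and does not have pattern $\Pi$ with edge lengths in $Z$. Fix one such realization of $h$. Since bi-Lipschitz maps preserve null sets, $\eps Z$ has measure zero in the range of every chart. By Lemma \ref{chart1}, $Z$ has measure zero in a neighborhood of every point of $C(\Pi)$. Hence $Z$ has measure zero.
\end{proof}

\end{document}
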